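\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\Pb}{\overline{\Phi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm{d}}

\title{The Cube Has the Least Mean Width\\ among Circumscribed Polytopes with $2n$ Facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $n\ge2$, the cube is the unique polytope of least mean width among the convex polytopes that have at most $2n$ facets and contain a given ball. No symmetry and no combinatorial type are assumed. Equivalently, the regular cross-polytope has the least $\ell$-norm among the polytopes with at most $2n$ vertices in the unit ball. The proof writes the maximum of a Gaussian linear functional over the polytope as a weighted sum of Lagrange multipliers. Each multiplier is the excess of a standard Gaussian variable over an independent threshold, and exactly $n$ multipliers are positive.

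The same argument gives an explicit lower bound for any number $N$ of facets. This bound is attained for $N=2n$, and it is asymptotically attained when $N/n\to\infty$ and $\log N=o(n)$. We also prove a stability estimate with the optimal exponent $1/2$ and a constant that is polynomial in $n$. As a corollary, among convex bodies of given mean width, balls are the hardest to enclose in a polytope with $2n$ facets and small mean width.
\end{abstract}

\section{Introduction}

\subsection{Circumscribed polytopes of least mean width}

Let $n\ge2$ and let $K\subset\R^n$ be a convex polytope with $N$ facets that contains the Euclidean unit ball $B^n$. We write it as
\begin{equation}\label{e:K}
K=\big\{x\in\R^n\ :\ \ip{x}{u_i}\le c_i,\ 1\le i\le N\big\},
\end{equation}
where $u_1,\dots,u_N$ are the outer unit normals of the facets and $c_i\ge1$. Its support function is $h_K(y):=\max_{x\in K}\ip{x}{y}$. Its mean width is
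\begin{equation}\label{e:width}
w(K):=2\int_{\mathbb S^{n-1}}h_K\,\dd\sigma=\frac{2\,\E h_K(G)}{\E|G|},
\end{equation}
where $\sigma$ is the uniform probability measure on the sphere and $G$ is a standard Gaussian vector in $\R^n$.

How small can $w(K)$ be for a given $N$? In $\R^3$ the mean width is proportional to the edge curvature, and the question belongs to L.~Fejes T\'oth's study of the extremal properties of regular polyhedra \cite{FT}. In arbitrary dimension, the answer is known for $N=n+1$, where the regular simplex is optimal \cite{BS}. The next value of $N$ for which a regular polytope exists in every dimension is $N=2n$. To our knowledge, this case was open for every $n\ge4$. We settle it in all dimensions.

\begin{theorem}\label{thm:cube}
Let $K\subset\R^n$ be a convex polytope with at most $2n$ facets that contains $B^n$. Then
\begin{equation}\label{e:cube}
\E h_K(G)\ \ge\ n\sqrt{\frac2\pi},
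\qquad\text{that is,}\qquad
w(K)\ \ge\ w\big([-1,1]^n\big)=\frac{2n\,\Gamma(\frac n2)}{\sqrt\pi\,\Gamma(\frac{n+1}2)}.
\end{equation}
Equality holds if and only if $K$ is a cube circumscribed about $B^n$.
\end{theorem}

A centrally symmetric polytope with $2n$ facets is a parallelepiped, and parallelepipeds are covered by \cite{BS}. The content of Theorem~\ref{thm:cube} is therefore the absence of symmetry. The competitors include, for instance, the duals of neighbourly polytopes, which have exponentially more vertices than the cube and, for $n\ge4$, no pair of disjoint facets.

\subsection{The mean width as a sum of spacings}

By linear programming duality, the maximum of the Gaussian field $x\mapsto\ip{x}{G}$ on $K$ equals $\sum_ic_i\theta_i$, where $\theta_i\ge0$ is the multiplier of the $i$-th constraint. We use two properties of these multipliers. The first is that each of them is a spacing,
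\[
\theta_i=\big(\ip{G}{u_i}-a_i\big)_+ ,
\]
where the threshold $a_i$ depends only on the projection of $G$ onto $u_i^\perp$. In particular, $a_i$ is independent of $\ip{G}{u_i}$. The second is that exactly $n$ multipliers are positive, almost surely.

The law of $a_i$ depends on the whole combinatorial structure of $K$, but we never need to compute it. Given $a_i$, the mean of $\theta_i$ is a strictly convex function of the probability that $\theta_i>0$. By the second property, these probabilities average to $n/N$. When $N=2n$, the least possible value of $\sum_i\E\theta_i$ thus corresponds to thresholds that all vanish, and this is what happens for the cube.

\subsection{Contributions and outline}

\paragraph{Main contributions.}
\begin{itemize}
\item[(C1)] \textbf{Optimality of the cube.} The inequality \eqref{e:cube} and its equality case (Theorem~\ref{thm:cube}).
\item[(C2)] \textbf{Any number of facets.} An explicit lower bound for the tails of the multipliers and for the mean width (Theorem~\ref{thm:general}). The bound on the mean width is asymptotically attained for superlinear and subexponential $N$ (Proposition~\ref{prop:sharp}).
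\item[(C3)] \textbf{Stability.} A polytope whose mean width is within a factor $1+\varepsilon$ of the minimum is within $O(n^{7/2}\sqrt\varepsilon)$ of a cube, and the exponent of $\varepsilon$ is optimal (Theorem~\ref{thm:stability}).
\end{itemize}
We do not identify the minimizers for $n+1<N<2n$, and we treat no intrinsic volume other than the mean width.

\paragraph{Outline.} Section~\ref{sec:multipliers} defines the multipliers and gives their conditional law. Section~\ref{sec:bounds} proves the lower bounds. Section~\ref{sec:stability} states the stability estimate, and Section~\ref{sec:examples} gives three applications. Two proofs and a table of notation are placed in the appendices.

\subsection{Related works}

Extremal problems for polyhedra in $\R^3$ with given numbers of faces, edges and vertices are surveyed in \cite{FT,Florian}. The classical arguments rely on Euler's formula, which determines the maximal number of edges and vertices from the number of faces. The cube attains this maximum in $\R^3$ but not in higher dimensions. The closest work in arbitrary dimension is that of B\"or\"oczky and Schneider \cite{BS}, who studied circumscribed simplices and circumscribed parallelepipeds of minimal mean width. The opposite problem, maximizing the mean width of a simplex inscribed in a ball, was solved recently by Mulgund \cite{Mulgund}.

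For general $N$, the volume estimates of Carl and Pajor \cite{CP} and Gluskin \cite{Gluskin} give the order of magnitude of the least mean width, up to absolute constants. Hoehner, Sch\"utt and Werner \cite{HSW} give the order of the excess $w(K)-w(B^n)$ when $N$ is very large. These estimates do not yield the exact minimum for $N=2n$.

Sharp inequalities in the other direction are known when $B^n$ is the John ellipsoid of $K$. The cube then has the \emph{largest} mean width among symmetric bodies \cite{SS}, and the regular simplex has the largest mean width among all bodies \cite{Barthe}. A stability version of the latter result is proved in \cite{BFH}. We make no assumption on the John ellipsoid.

The ingredients of our proof have antecedents in statistics and optimization. In selective inference, the event that a Gaussian field is maximized at a given location is written as a half-line for one Gaussian coordinate, with an endpoint that depends only on a regression remainder. See Taylor, Loftus and Tibshirani \cite{TLT}, and Aza\"is, Dalmao and De Castro \cite{ADD}, who call this endpoint the second maximum. Lemma~\ref{lem:threshold} is a statement of this kind, with a facet in place of a point. Conditioning on the optimal basis of a random linear program goes back to Dyer, Frieze and McDiarmid \cite{DFM}, and counting the active constraints is the basis of the sampling lemma of G\"artner and Welzl \cite{GW}. The convexity used in \eqref{e:tail} is the one behind the Gaussian shift inequality of Kuelbs and Li \cite{KL}. We prove below the versions that we need.

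\section{The multipliers of a Gaussian linear functional}\label{sec:multipliers}

\subsection{Coordinates in the normal fan}

The polar polytope $K^\circ$ has vertices $u_i/c_i$ and contains the origin in its interior. Fix a triangulation of its boundary complex with no new vertices, for instance a pulling triangulation \cite{DRS}. The cones over its simplices form a complete simplicial fan $\mathcal F$. This fan refines the normal fan of $K$, and its rays are spanned by $u_1,\dots,u_N$.

Every $y\in\R^n$ lies in the relative interior of exactly one cone of $\mathcal F$. Hence it has a unique expansion
\begin{equation}\label{e:expansion}
y=\sum_{i=1}^N\theta_i(y)\,u_i,\qquad\theta_i(y)\ge0,
\end{equation}
in which the vectors $u_i$ with $\theta_i(y)>0$ generate a cone of $\mathcal F$. We call $\theta_i$ the $i$-th \emph{multiplier}. It is linear on each closed cone of $\mathcal F$, so it is continuous and positively homogeneous of degree one. Moreover $\theta_i(u_j)=\delta_{ij}$.

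\begin{lemma}\label{lem:basic}
The multipliers satisfy
\begin{align}
&h_K(y)=\sum_{i=1}^Nc_i\,\theta_i(y)\quad\text{for all }y\in\R^n,\label{e:duality}\\
&\sum_{i=1}^N\mathbf 1\{\theta_i(G)>0\}=n\quad\text{almost surely},\label{e:count}\\
&\theta_i(y+tu_i)=\theta_i(y)+t\quad\text{whenever }\theta_i(y)>0\text{ and }t\ge-\theta_i(y).\label{e:shift}
\end{align}
\end{lemma}

\begin{proof}
The function $h_K$ is linear on each cone of the normal fan, and $h_K(u_i)=c_i$. This gives \eqref{e:duality}. Almost surely, $G$ lies in the interior of an $n$-dimensional cone of $\mathcal F$, and such a cone has exactly $n$ generators. This gives \eqref{e:count}. Finally, if $\theta_i(y)>0$, then $u_i$ is a generator of the smallest cone containing $y$. For $t\ge-\theta_i(y)$ the vector $y+tu_i$ lies in the same closed cone, and only its $i$-th coefficient differs from that of $y$. This gives \eqref{e:shift}.
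\end{proof}

\subsection{The threshold of a facet}

\begin{lemma}\label{lem:threshold}
For each $i$ there is a Borel function $a_i:u_i^\perp\to\R$ such that
\begin{equation}\label{e:threshold}
\theta_i(z+su_i)=\big(s-a_i(z)\big)_+\qquad\text{for all }z\in u_i^\perp,\ s\in\R.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z\in u_i^\perp$ and put $f(s):=\theta_i(z+su_i)$. As $s\to+\infty$, homogeneity and continuity give $f(s)/s=\theta_i(z/s+u_i)\to1$. So we can choose $s_0$ with $f(s_0)>0$. Set $a:=s_0-f(s_0)$. By \eqref{e:shift}, $f(s)=s-a$ for all $s\ge a$. In particular $f(a)=0$.

Suppose that $f(s)>0$ for some $s<a$. Then \eqref{e:shift} gives $f(a)=f(s)+a-s>0$, a contradiction. Hence $f(s)=(s-a)_+$ for all $s$. The function $a_i(z)=\lim_{s\to+\infty}\big(s-\theta_i(z+su_i)\big)$ is a pointwise limit of continuous functions, so it is Borel.
\end{proof}

\begin{remark}
When $K$ is simple, $\mathcal F$ is the normal fan itself. Then $s\ge a_i(z)$ holds exactly when the facet $F_i$ with normal $u_i$ contains a maximizer of $\ip{\cdot}{z+su_i}$ on $K$. Solving this condition for $s$ gives
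\[
a_i(z)=\sup_{x\in K\setminus F_i}\frac{\ip{x}{z}-h_{F_i}(z)}{c_i-\ip{x}{u_i}} .
\]
This is the analogue for a facet of the second maximum of \cite{ADD}. We will not use this formula.
\end{remark}

\subsection{The conditional law of a multiplier}

Let $\varphi$ be the standard Gaussian density and let $\Pb(a):=\int_a^\infty\varphi$. Put
\[
g_i:=\ip{G}{u_i},\qquad Z_i:=G-g_iu_i,\qquad U_i:=\Pb\big(a_i(Z_i)\big)\in(0,1).
\]
We write $\theta_i$ for $\theta_i(G)$. For $p\in(0,1)$ and $a=\Pb^{-1}(p)$, define
\begin{equation}\label{e:psi}
\psi(p):=\int_0^\infty\Pb(a+t)\,\dd t=\int_0^\infty t\,\varphi(a+t)\,\dd t=\varphi(a)-a\Pb(a).
\end{equation}

\begin{proposition}\label{prop:law}
For every $i$ and every $t\ge0$,
\begin{equation}\label{e:law}
\P(\theta_i>t\mid Z_i)=\Pb\big(t+\Pb^{-1}(U_i)\big)\qquad\text{and}\qquad\E[\theta_i\mid Z_i]=\psi(U_i).
\end{equation}
Moreover,
\begin{equation}\label{e:mass}
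\sum_{i=1}^N\E U_i=n.
\end{equation}
\end{proposition}

\begin{proof}
The variable $g_i$ is standard Gaussian and independent of $Z_i$. By Lemma~\ref{lem:threshold}, we have $\theta_i=(g_i-a_i(Z_i))_+$. This gives the first formula in \eqref{e:law}, and integration in $t$ gives the second. Taking $t=0$ shows that $\E U_i=\P(\theta_i>0)$, so \eqref{e:mass} follows from \eqref{e:count}.
\end{proof}

\begin{lemma}\label{lem:convex}
We have $\psi(\frac12)=1/\sqrt{2\pi}$, $\psi'(\frac12)=\sqrt{\pi/2}$ and $\psi(0^+)=0$. On $(0,1)$, we have $\psi''\ge\sqrt{\pi/2}>1$.
\end{lemma}

\begin{proof}
With $p=\Pb(a)$ we have $\dd p/\dd a=-\varphi(a)$. Differentiating \eqref{e:psi} gives
\[
\psi'(p)=\frac{\Pb(a)}{\varphi(a)},\qquad\psi''(p)=\frac{\varphi(a)-a\Pb(a)}{\varphi(a)^2}.
\]
The stated values correspond to $a=0$ and to $a\to+\infty$. By the second expression in \eqref{e:psi},
\[
\psi''(p)=\sqrt{2\pi}\int_0^\infty t\,e^{(a-t)^2/2-t^2}\,\dd t\ \ge\ \sqrt{2\pi}\int_0^\infty t\,e^{-t^2}\,\dd t=\sqrt{\frac\pi2}.\qedhere
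\]
\end{proof}

\section{Lower bounds for the mean width}\label{sec:bounds}

\subsection{Any number of facets}

Since $K$ is bounded, $N\ge n+1$, and so $n/N\in(0,1)$.

\begin{theorem}\label{thm:general}
Let $K\subset\R^n$ be a convex polytope with $N$ facets that contains $B^n$. For every $t\ge0$,
\begin{equation}\label{e:tail}
\frac1N\sum_{i=1}^N\P(\theta_i>t)\ \ge\ \Pb\big(t+\Pb^{-1}(n/N)\big).
\end{equation}
Consequently,
\begin{equation}\label{e:general}
\E h_K(G)\ \ge\ N\,\psi(n/N).
\end{equation}
The right-hand side of \eqref{e:general} decreases with $N$, so this bound also holds when $K$ has at most $N$ facets.
\end{theorem}

\begin{proof}
The function $p\mapsto\Pb(t+\Pb^{-1}(p))$ has derivative $\exp(-t\,\Pb^{-1}(p)-t^2/2)$. This derivative is nondecreasing in $p$, so the function is convex. Let $I$ be uniform on $\{1,\dots,N\}$ and independent of $G$. By \eqref{e:mass}, $\E U_I=n/N$. Jensen's inequality for $U_I$, together with \eqref{e:law}, gives \eqref{e:tail}.

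Integrating \eqref{e:tail} over $t\ge0$ gives $\sum_i\E\theta_i\ge N\psi(n/N)$. Then \eqref{e:general} follows from \eqref{e:duality} and $c_i\ge1$. Finally, $\psi$ is strictly convex with $\psi(0^+)=0$, so $\psi(p)/p$ is increasing. Hence $N\psi(n/N)$ decreases with $N$.
\end{proof}

For $N=2n$ the bound \eqref{e:general} is attained, as we show next. It also has the right leading constant when $N/n$ is large. The following statement is proved in Appendix~\ref{app:sharp}.

\begin{proposition}\label{prop:sharp}
Let $n\to\infty$ and $N/n\to\infty$, with $\log N=o(n)$. Then the infimum of $\E h_K(G)$ over the polytopes $K\supset B^n$ with at most $N$ facets equals
\[
(1+o(1))\,N\psi(n/N)=(1+o(1))\,\frac{n}{\sqrt{2\log(N/n)}} .
\]
\end{proposition}

\subsection{Polytopes with at most \texorpdfstring{$2n$}{2n} facets}

The support function of $[-1,1]^n$ is the $\ell_1$ norm, whose Gaussian mean is $n\sqrt{2/\pi}$. We define the deficit of $K$ by
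\[
D(K):=\E h_K(G)-n\sqrt{2/\pi}.
\]
We also introduce the gap between $\psi$ and its tangent at $\frac12$,
\begin{equation}\label{e:Delta}
\Delta(p):=\psi(p)-\frac1{\sqrt{2\pi}}-\sqrt{\frac\pi2}\,\Big(p-\frac12\Big)\ \ge\ \frac12\Big(p-\frac12\Big)^2 .
\end{equation}
The inequality in \eqref{e:Delta} comes from Lemma~\ref{lem:convex}. The deficit has an exact decomposition.

\begin{proposition}\label{prop:deficit}
Let $\beta:=\sqrt{\pi/8}-1/\sqrt{2\pi}>\frac15$. For every polytope $K$ as in \eqref{e:K},
\begin{equation}\label{e:deficit}
D(K)=\beta\,(2n-N)+\sum_{i=1}^N(c_i-1)\E\theta_i+\sum_{i=1}^N\E\Delta(U_i).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e:duality} and \eqref{e:law}, $\E h_K(G)=\sum_i(c_i-1)\E\theta_i+\sum_i\E\psi(U_i)$. By \eqref{e:Delta} and \eqref{e:mass},
\[
\sum_{i=1}^N\E\psi(U_i)-\sum_{i=1}^N\E\Delta(U_i)=\frac N{\sqrt{2\pi}}+\sqrt{\frac\pi2}\Big(n-\frac N2\Big)=n\sqrt{\frac2\pi}+\beta\,(2n-N).\qedhere
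\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
When $N\le2n$, all three terms in \eqref{e:deficit} are nonnegative. This proves the first inequality in \eqref{e:cube}. The second is equivalent to it, by \eqref{e:width} and $\E|G|=\sqrt2\,\Gamma(\frac{n+1}2)/\Gamma(\frac n2)$. Circumscribed cubes give equality.

Conversely, suppose that $D(K)=0$. Then all three terms in \eqref{e:deficit} vanish. The first gives $N=2n$. The second gives $c_i=1$ for all $i$, because $\E\theta_i=\E\psi(U_i)>0$. The third gives $U_i=\frac12$, that is $a_i(Z_i)=0$, almost surely. By \eqref{e:threshold} and the continuity of $\theta_i$,
\begin{equation}\label{e:rigid}
\theta_i(y)=\ip{y}{u_i}_+\qquad\text{for all }y\in\R^n\text{ and all }i.
\end{equation}

Let $(u_j)_{j\in J}$ generate an $n$-dimensional cone of $\mathcal F$, and let $i\in J$. In the interior of this cone $\theta_i>0$, so \eqref{e:rigid} reads $\theta_i(y)=\ip{y}{u_i}$. By continuity the same identity holds on the closed cone. At $y=u_j$ it gives $\ip{u_j}{u_i}=\delta_{ij}$. Thus every $n$-dimensional cone of $\mathcal F$ is generated by an orthonormal basis.

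Fix such a set $J$ and an index $j\in J$. Since $\mathcal F$ is complete, the cone generated by $(u_i)_{i\in J\setminus\{j\}}$ is a face of a second $n$-dimensional cone. The remaining generator of that cone is a unit vector, different from $u_j$ and orthogonal to $u_i$ for all $i\in J\setminus\{j\}$. It is therefore $-u_j$. Hence the $2n$ facet normals are the vectors $\pm u_j$, $j\in J$, and $K$ is a cube circumscribed about $B^n$.
\end{proof}

\section{Stability}\label{sec:stability}

The last sum in \eqref{e:deficit} controls the distance between $\theta_i$ and $(g_i)_+$. Inserting this information into the expansion \eqref{e:expansion} gives approximate moment identities for the facet normals. These identities lead to the following estimate, proved in Appendix~\ref{app:stability}.

\begin{theorem}\label{thm:stability}
Let $K\subset\R^n$ be a convex polytope with at most $2n$ facets that contains $B^n$. Let $\varepsilon\ge0$, and suppose that
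\[
w(K)\le(1+\varepsilon)\,w\big([-1,1]^n\big)\qquad\text{and}\qquad\tau:=1100\,n^{7/2}\sqrt\varepsilon\le1 .
\]
Then $K$ has exactly $2n$ facets, and there is a cube $Q$ circumscribed about $B^n$ such that
\[
(1-\tau)\,Q\subset K\subset(1+\tau)\,Q .
\]
\end{theorem}

\begin{remark}[The exponent is optimal]
Fix $n$. Let $K_t$ be the product of $[-1,1]^{n-2}$ and a rhombus of angle $\frac\pi2-t$ circumscribed about the unit disc. The rhombus has perimeter $8/\cos t$, and $\E h_K(G)$ is additive under orthogonal products. So the relative excess in mean width is $\varepsilon=\frac2n(1/\cos t-1)\sim t^2/n$ as $t\downarrow0$. The farthest vertex of $K_t$ has squared norm $n-2+2/(1-\sin t)$, while the vertices of $Q$ have squared norm $n$. Hence $K_t\subset(1+\tau)Q$ forces $\tau\ge(1+o(1))\,t/n$, which is of order $\sqrt\varepsilon$. We have not tried to optimize the power of $n$.
\end{remark}

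\section{Examples}\label{sec:examples}

\subsection{Enclosing a convex body}

For a convex body $L\subset\R^n$, let $m(L)$ be the infimum of $w(K)$ over the polytopes $K\supset L$ with at most $2n$ facets. The next statement is the counterpart, for all such polytopes, of the inequalities proved in \cite{BS} for simplices and for parallelepipeds.

\begin{corollary}
Among convex bodies $L$ of given mean width, balls maximize $m(L)$. More precisely,
\[
\max_L\ \frac{m(L)}{w(L)}=\frac{n\,\Gamma(\frac n2)}{\sqrt\pi\,\Gamma(\frac{n+1}2)} .
\]
\end{corollary}

\begin{proof}
Take an orthonormal basis and let $w_1,\dots,w_n$ be the widths of $L$ in its directions. The box circumscribed about $L$ in this basis has mean width $\frac1{2n}(w_1+\dots+w_n)\,w([-1,1]^n)$. Averaging over a uniformly random basis gives $m(L)\le\frac12w(L)\,w([-1,1]^n)$. For $L=B^n$ we have $w(L)=2$, and Theorem~\ref{thm:cube} shows that equality holds.
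\end{proof}

\subsection{The \texorpdfstring{$\ell$}{l}-norm of a polytope with \texorpdfstring{$2n$}{2n} vertices}

Let $P$ be a convex body with the origin in its interior. Its $\ell$-norm is $\ell(P):=\E\|G\|_P$, where $\|\cdot\|_P=h_{P^\circ}$ is the gauge of $P$. Applying Theorem~\ref{thm:cube} to $P^\circ$ gives the dual statement.

\begin{corollary}
Let $P\subset B^n$ be a polytope with at most $2n$ vertices and with the origin in its interior. Then $\ell(P)\ge n\sqrt{2/\pi}$. Equality holds if and only if $P$ is a regular cross-polytope inscribed in $B^n$.
\end{corollary}

\subsection{Basis pursuit of white noise}

Let $A$ be an $n\times m$ matrix of rank $n$ whose columns have norm at most one. By linear programming duality, $\min\{\|b\|_1:Ab=y\}=h_K(y)$ with $K=\{x:\|A^\top x\|_\infty\le1\}$. This polytope contains $B^n$ and has at most $2m$ facets. Theorem~\ref{thm:general} gives
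\[
\E\min\big\{\|b\|_1:Ab=G\big\}\ \ge\ 2m\,\psi\Big(\frac n{2m}\Big)=m\,\E\big(|\xi|-z\big)_+ ,
\]
where $\xi$ is standard Gaussian and $z\ge0$ is defined by $\P(|\xi|>z)=n/m$. The right-hand side is the mean $\ell_1$ norm of $m$ standard Gaussian variables after soft thresholding at the level that keeps $n$ of them on average. It equals $n\sqrt{2/\pi}$ for $m=n$, and it exceeds $0.59\,n$ for $m=2n$. No incoherence of the dictionary is required.

\begin{thebibliography}{99}
\small

\bibitem{ADD} J.-M. Aza\"is, F. Dalmao and Y. De Castro. Second maximum of a Gaussian random field and exact ($t$-)spacing test. arXiv:2406.18397, 2024.

\bibitem{Barthe} F. Barthe. An extremal property of the mean width of the simplex. \emph{Math. Ann.} 310 (1998), 685--693.

\bibitem{BFH} K. J. B\"or\"oczky, F. Fodor and D. Hug. Strengthened inequalities for the mean width and the $\ell$-norm. arXiv:2001.10706, 2020.

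\bibitem{BS} K. B\"or\"oczky Jr. and R. Schneider. Circumscribed simplices of minimal mean width. \emph{Beitr\"age Algebra Geom.} 48 (2007), 217--224.

\bibitem{BW} K. B\"or\"oczky Jr. and G. Wintsche. Covering the sphere by equal spherical balls. In \emph{Discrete and Computational Geometry: The Goodman--Pollack Festschrift}, Springer, 2003, 235--251.

\bibitem{CP} B. Carl and A. Pajor. Gelfand numbers of operators with values in a Hilbert space. \emph{Invent. Math.} 94 (1988), 479--504.

\bibitem{DRS} J. A. De Loera, J. Rambau and F. Santos. \emph{Triangulations: Structures for Algorithms and Applications}. Springer, 2010.

\bibitem{DFM} M. E. Dyer, A. M. Frieze and C. J. H. McDiarmid. On linear programs with random costs. \emph{Math. Programming} 35 (1986), 3--16.

\bibitem{FT} L. Fejes T\'oth. \emph{Regular Figures}. Pergamon Press, 1964.

\bibitem{Florian} A. Florian. Extremum problems for convex discs and polyhedra. In \emph{Handbook of Convex Geometry}, North-Holland, 1993, 177--221.

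\bibitem{GW} B. G\"artner and E. Welzl. A simple sampling lemma: analysis and applications in geometric optimization. \emph{Discrete Comput. Geom.} 25 (2001), 569--590.

\bibitem{Gluskin} E. D. Gluskin. Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces. \emph{Mat. Sb.} 136 (1988), 85--96.

\bibitem{HSW} S. Hoehner, C. Sch\"utt and E. M. Werner. Dual volume approximation of the Euclidean ball by polytopes with a fixed number of $k$-faces. arXiv:2608.02554, 2026.

\bibitem{KL} J. Kuelbs and W. V. Li. Some shift inequalities for Gaussian measures. In \emph{High Dimensional Probability}, Progr. Probab. 43, Birkh\"auser, 1998, 233--243.

\bibitem{Mulgund} A. Mulgund. Stochastic domination of Gaussian maxima: a resolution of the weak simplex conjecture. arXiv:2607.14087, 2026.

\bibitem{SS} G. Schechtman and M. Schmuckenschl\"ager. A concentration inequality for harmonic measures on the sphere. In \emph{Geometric Aspects of Functional Analysis}, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995, 255--273.

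\bibitem{TLT} J. E. Taylor, J. R. Loftus and R. J. Tibshirani. Inference in adaptive regression via the Kac--Rice formula. \emph{Ann. Statist.} 44 (2016), 743--770.

\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:stability}}\label{app:stability}

Write $D:=D(K)$ and $\rho_{ij}:=\ip{u_i}{u_j}$. Set
\[
\eta:=3n(n+2)\sqrt\varepsilon,\qquad\delta:=58\,n^{3/2}\eta .
\]
Since $n+2\le2n$, we have $\delta\le348\,n^{7/2}\sqrt\varepsilon\le\tau/3\le\frac13$. In particular $\eta\le\frac1{100}$. The hypotheses also give $D\le\varepsilon n<\frac15$. By \eqref{e:deficit}, it follows that
\begin{equation}\label{e:A0}
N=2n,\qquad\sum_i\E\Delta(U_i)\le D,\qquad(c_i-1)\E\theta_i\le D\ \text{ for all }i.
\end{equation}

\paragraph{Step 1: the multipliers.}
Put $r_i(y):=\theta_i(y)-\ip{y}{u_i}_+$. Given $Z_i$, the variable $r_i(G)=(g_i-a_i(Z_i))_+-(g_i)_+$ does not change sign. Hence
\[
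\E|r_i(G)|=\E\big|\psi(U_i)-\psi(\tfrac12)\big|\le\sqrt{\pi/2}\;\E\big|U_i-\tfrac12\big|+\E\Delta(U_i).
\]
By \eqref{e:Delta} and \eqref{e:A0}, $\sum_i\E(U_i-\frac12)^2\le2D$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{e:A1}
\sum_{i=1}^{2n}\E|r_i(G)|\le\sqrt{2\pi nD}+D\le3\sqrt{nD}\le3n\sqrt\varepsilon .
\end{equation}

\paragraph{Step 2: two moment identities.}
The function $|r_i|$ is positively homogeneous of degree one, and $\E|G|^3=(n+1)\E|G|$. In polar coordinates this gives $\E[|r_i(G)|\,(1+|G|^2)]=(n+2)\E|r_i(G)|$.

Let $F$ be a random variable with $|F|\le1+|G|^2$. Multiply \eqref{e:expansion} at $y=G$ by $F$ and take expectations. By \eqref{e:A1},
\[
\Big|\E[FG]-\sum_i\E\big[F\,(g_i)_+\big]\,u_i\Big|\le\eta .
\]
For $F=g_j$ we have $\E[FG]=u_j$ and $\E[F(g_i)_+]=\rho_{ij}/2$. For $F=g_j^2-1$ we have $\E[FG]=0$ and $\E[F(g_i)_+]=\rho_{ij}^2/\sqrt{2\pi}$. Therefore, for every $j$,
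\begin{equation}\label{e:A2}
\Big|\sum_i\rho_{ij}u_i-2u_j\Big|\le2\eta,\qquad\Big|\sum_i\rho_{ij}^2u_i\Big|\le3\eta .
\end{equation}

\paragraph{Step 3: the normals form nearly opposite pairs.}
Take the inner product of both vectors in \eqref{e:A2} with $u_j$. We get
\[
\Big|\sum_{i\ne j}\rho_{ij}^2-1\Big|\le2\eta,\qquad\Big|\sum_{i\ne j}\rho_{ij}^3+1\Big|\le3\eta,
\qquad\text{and so}\qquad\sum_{i\ne j}\rho_{ij}^2(1+\rho_{ij})\le5\eta .
\]
Let $j'$ minimize $\rho_{ij}$ over $i\ne j$. Then $(1+\rho_{j'j})(1-2\eta)\le5\eta$. Since $\eta\le\frac1{100}$, this gives
\begin{equation}\label{e:A3}
1+\rho_{j'j}\le6\eta,\qquad1-\rho_{j'j}^2\le12\eta,\qquad\sum_{i\ne j,j'}\rho_{ij}^2\le14\eta .
\end{equation}
In particular, $j'$ is the only index $i$ with $\rho_{ij}<-\frac12$. Hence $(j')'=j$, and the $2n$ indices split into $n$ pairs. The second bound in \eqref{e:A2}, together with \eqref{e:A3}, yields
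\begin{equation}\label{e:A4}
|u_j+u_{j'}|\le3\eta+12\eta+14\eta=29\eta .
\end{equation}

\paragraph{Step 4: different pairs are nearly orthogonal.}
Let $k\notin\{j,j'\}$. Take the inner product of the first vector in \eqref{e:A2} with $u_k$. The terms $i=j$ and $i=k$ cancel the term $-2\rho_{jk}$. By \eqref{e:A3} and the Cauchy--Schwarz inequality, the terms with $i\notin\{j,j',k,k'\}$ contribute at most $14\eta$ in absolute value. Thus
\[
\big|\rho_{j'j}\,\rho_{j'k}+\rho_{k'j}\,\rho_{k'k}\big|\le16\eta .
\]
By \eqref{e:A3} and \eqref{e:A4}, each of the two products is within $35\eta$ of $\rho_{jk}$. Hence $|\rho_{jk}|\le43\eta$.

\paragraph{Step 5: the cube.}
Choose one normal in each pair, and let $M$ be the $n\times n$ matrix with these columns. By Step 4, $\|M^\top M-\Id\|\le43n\eta$ in operator norm. Write $M=O(M^\top M)^{1/2}$ with $O$ orthogonal. Since $|\sqrt s-1|\le|s-1|$ for $s\ge0$, we get $\|M-O\|\le43n\eta$.

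Put $Q:=O[-1,1]^n$. By \eqref{e:A4}, its outer unit normals can be numbered $v_1,\dots,v_{2n}$ so that $|u_i-v_i|\le43n\eta+29\eta\le58n\eta$. Since $|x|\le\sqrt n\,\|x\|_Q$, we have
\begin{equation}\label{e:A5}
\big|\ip{x}{u_i}-\ip{x}{v_i}\big|\le\delta\,\|x\|_Q\qquad\text{for all }x\in\R^n\text{ and all }i.
\end{equation}
By \eqref{e:A1}, $\E\theta_i\ge1/\sqrt{2\pi}-\eta\ge\frac13$. So \eqref{e:A0} gives $1\le c_i\le1+3\varepsilon n\le1+\delta$.

If $\|x\|_Q\le1-\delta$, then \eqref{e:A5} gives $\ip{x}{u_i}\le(1+\delta)(1-\delta)\le c_i$ for all $i$. Hence $(1-\delta)Q\subset K$. If $x\in K$, then $\|x\|_Q=\max_i\ip{x}{v_i}\le1+\delta+\delta\|x\|_Q$. Since $\delta\le\frac13$, this gives $\|x\|_Q\le(1+\delta)/(1-\delta)\le1+3\delta$. Both inclusions of the theorem follow from $3\delta\le\tau$.\qed

\section{Proof of Proposition~\ref{prop:sharp}}\label{app:sharp}

Put $\lambda:=N/n$ and $z:=\Pb^{-1}(1/\lambda)$. The usual Gaussian tail estimates give $z\sim\sqrt{2\log\lambda}$ and $\varphi(z)-z\Pb(z)\sim\Pb(z)/z$. Hence $N\psi(n/N)\sim n/\sqrt{2\log\lambda}$. By Theorem~\ref{thm:general}, it remains to construct polytopes that match this value.

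We use the covering theorem of B\"or\"oczky and Wintsche \cite{BW}: for $b\ge4$ and $0<\alpha<\pi/2$, the sphere $\mathbb S^{b-1}$ can be covered by caps of angular radius $\alpha$ so that no point lies in more than $400\,b\log b$ caps. Let $\kappa_b$ be the volume of $B^b$. A cap of radius $\alpha$ has area at least $\kappa_{b-1}\sin^{b-1}\alpha$, and the sphere has area $b\kappa_b\le2b\,\kappa_{b-1}$. So the covering has at most $800\,b^2\log b\,/\sin^{b-1}\alpha$ caps.

Let $b_0:=\min\{n,\lceil(\log\lambda)^2\rceil\}$, and write $n$ as a sum of integers $b\in[b_0,2b_0]$. Uniformly in these summands, $\log\lambda=o(b)$ and $\log b=o(\log\lambda)$. For each summand, define $\alpha\in(0,\pi/2)$ by
\[
\sin^{b-1}\alpha=\frac{800\,b\log b}{\lambda} .
\]
Then $\cos^2\alpha=(1+o(1))\,2\log\lambda/b$, and the covering has at most $\lambda b$ caps. The half-spaces supporting $B^b$ at the centres of these caps intersect in a polytope $K_b$ with
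\[
B^b\subset K_b\subset\frac1{\cos\alpha}\,B^b .
\]
If $G_b$ is a standard Gaussian vector in $\R^b$, it follows that
\[
\E h_{K_b}(G_b)\le\frac{\sqrt b}{\cos\alpha}=(1+o(1))\,\frac b{\sqrt{2\log\lambda}} .
\]
Let $K$ be the orthogonal product of the polytopes $K_b$ over all summands. It contains $B^n$ and has at most $\lambda n=N$ facets. Its support function is the sum of those of its factors, so $\E h_K(G)\le(1+o(1))\,n/\sqrt{2\log\lambda}$.\qed

\section{Notation}

\begin{center}
\small
\begin{tabular}{ll}
\toprule
$B^n$, $|\cdot|$ & Euclidean unit ball and Euclidean norm of $\R^n$\\
$N$, $u_i$, $c_i$ & Number of facets of $K$, their outer unit normals and their distances to the origin\\
$h_K$, $w(K)$, $K^\circ$ & Support function, mean width and polar body of $K$\\
$\|\cdot\|_P$ & Gauge of a convex body $P$\\
$\mathcal F$ & Simplicial refinement of the normal fan of $K$, with the same rays\\
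$\theta_i$, $a_i$ & Multiplier and threshold of the $i$-th facet, see \eqref{e:expansion} and \eqref{e:threshold}\\
$G$, $g_i$, $Z_i$ & Standard Gaussian vector, its coordinate along $u_i$ and its projection onto $u_i^\perp$\\
$U_i$ & Conditional probability that $\theta_i(G)>0$ given $Z_i$\\
$\varphi$, $\Pb$ & Standard Gaussian density and upper tail\\
$\psi$, $\Delta$ & Mean of a multiplier as a function of $U_i$, and the gap between $\psi$ and its tangent at $\frac12$\\
$D(K)$ & Deficit $\E h_K(G)-n\sqrt{2/\pi}$\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
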